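\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\BB{\mathbb{B}}
\newcommand\fS{\mathfrak{S}}
\newcommand\sD{\mathcal{D}}
\newcommand\sN{\mathcal{N}}
\newcommand\tX{\tilde X}
\newcommand\eps{\varepsilon}
\newcommand\SU{\operatorname{SU}}
\newcommand\SO{\operatorname{SO}}
\newcommand\PU{\operatorname{PU}}
\newcommand\U{\operatorname{U}}
\newcommand\Hol{\operatorname{Hol}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\ind{\operatorname{ind}}
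\newcommand\ch{\operatorname{ch}}
\newcommand\cs{\operatorname{cs}}
\newcommand\sk{\operatorname{sk}}
\newcommand\Roh{\operatorname{Roh}}
\newcommand\Gl{\mathbf{Gl}}
\newcommand\lSW{\lambda_{\mathrm{SW}}}
\newcommand\lFO{\lambda_{\mathrm{FO}}}
\newcommand\Nsw{N_{\mathrm{sw}}}

\begin{document}
\title[Witten's conjecture for homology $S^1\times S^3$]
{PU(2) monopoles, SU(3) instantons, and Witten's conjecture for homology $S^1\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the conjecture of Mrowka, Ruberman, and Saveliev that the Seiberg-Witten invariant of a $\ZZ[\ZZ]$-homology $S^1\times S^3$ is the negative of its Furuta-Ohta instanton invariant. This is the analogue of Witten's conjecture for such manifolds. It follows that the Furuta-Ohta invariant reduces modulo two to the Rohlin invariant, and that every smooth homotopy $S^1\times S^3$ has Rohlin invariant zero. The proof compares two cobordisms with instanton number one, given by $\PU(2)$ monopoles and by anti-self-dual $\SU(3)$ connections.
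\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The $\PU(2)$-monopole cobordism was proposed by Pidstrigach and Tyurin \cite{PT}, and developed by Feehan and Leness \cite{FL1}, \cite{FL3}, \cite{FLMem}, in order to compare Donaldson and Seiberg-Witten invariants when $b^+>0$. In this article we apply it to manifolds with no second homology.

\subsection{Statement of results}
Let $X$ be a closed, oriented, smooth four-manifold with the integral homology of $S^1\times S^3$ and a chosen generator of $H^1(X;\ZZ)$. We call $X$ \emph{admissible} if its infinite cyclic cover $\tX$ has the rational homology of $S^3$. If $\tX$ has the integral homology of $S^3$, then $X$ is called a \emph{$\ZZ[\ZZ]$-homology $S^1\times S^3$}.

An admissible manifold has two gauge-theoretic invariants, which we recall in \S\ref{sec:Prelim}. The Furuta-Ohta invariant $\lFO(X)$ is one quarter of a signed count of irreducible representations $\pi_1(X)\to\SU(2)$ \cite{FO}, \cite{RS1}. The invariant $\lSW(X)$ of Mrowka, Ruberman, and Saveliev \cite{MRS} is a signed count of Seiberg-Witten monopoles, corrected by the index of a Dirac operator on a manifold with a periodic end. We use the sign conventions of \cite{MRS}.

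\begin{thm}
\label{thm:Main}
If $X$ is admissible, then $\lSW(X)=-\lFO(X)$.
\end{thm}

Let $Y\subset X$ be a connected hypersurface generating $H_3(X;\ZZ)$, with the induced spin structure, and let $Q$ be a spin manifold bounded by $Y$. The Rohlin invariant of $X$ is $\Roh(X)=\sigma(Q)/8\pmod 2$.

\begin{cor}
\label{cor:FO}
If $X$ is a $\ZZ[\ZZ]$-homology $S^1\times S^3$, then $\lFO(X)=\Roh(X)\pmod 2$. If $X$ is admissible and $\Roh(X)\neq0$, then $\pi_1(X)$ has an irreducible representation in $\SU(2)$.
\end{cor}

\begin{cor}
\label{cor:Homotopy}
Every smooth four-manifold homotopy equivalent to $S^1\times S^3$ has Rohlin invariant zero. An integral homology three-sphere with Rohlin invariant one has no simply connected, smooth homology cobordism to itself.
\end{cor}

\subsection{Witten's conjecture and Casson-type invariants}
For $b^+>1$, Feehan and Leness derived Witten's formula \cite{Witten} from a hypothesis on the gluing maps constructed in \cite{FL3}; see \cite{FLMem}, \cite{FLSC}. G\"ottsche, Nakajima, and Yoshioka proved the formula for projective surfaces \cite{GNY}. We use neither of these results.

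Theorem \ref{thm:Main} was conjectured for $\ZZ[\ZZ]$-homology $S^1\times S^3$ in \cite{MRS}, and the congruence in Corollary \ref{cor:FO} was conjectured in \cite{FO}. If $Y$ is an integral homology sphere with Casson invariant $\lambda(Y)$, then
\begin{equation}
\label{eq:Product}
\lFO(S^1\times Y)=\lambda(Y)=-\lSW(S^1\times Y)
\end{equation}
by \cite{RS1}, \cite{Lim}, \cite{MRS}. Lin, Ruberman, and Saveliev verified the conjecture for classes of finite-order mapping tori \cite{LRS2}. They used their Floer-theoretic formula for $\lSW(X)$, which applies when the cross-section $Y$ can be taken to be a rational homology sphere \cite{LRS1}. Ma obtained a surgery formula for $\lSW$ \cite{Ma}. We place no restriction on the cross-section.

Surgery theory, if it applied smoothly in dimension four, would produce a homotopy $S^1\times S^3$ with non-zero Rohlin invariant. The question of its existence was a principal motivation for both invariants \cite{RS2}, \cite{MRS}. The second part of Corollary \ref{cor:Homotopy} answers a question of Akbulut, for which partial results are due to Taubes \cite{Taubes} and Daemi \cite{Daemi}.

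\subsection{Some difficulties associated with the cobordism when $b_2=0$}
Both invariants count solutions on the trivial bundle, but there the moduli space of $\PU(2)$ monopoles modulo $S^1$ has dimension $-1$. We therefore take instanton number one. The objects to be counted then appear in the first level of the Uhlenbeck compactification, as in \cite{FLOne}. We fix the holonomy around a loop and the value of a Chern-Simons function. This cuts the moduli space of $\SU(2)$ instantons down to a four-manifold $Z$, and the monopole cobordism identifies the Seiberg-Witten count with a characteristic number of $Z$.

\begin{prob}
This characteristic number is a Donaldson-type invariant for instanton number one. The monopole cobordism does not relate it to flat connections.
\end{prob}

Our main observation is that $Z$ is also the reducible locus in a moduli space of $\SU(3)$ instantons. As in Donaldson's theorem on definite forms \cite{DonOrient}, the link of the reducibles is cobordant to the ends. Here the ends count flat $\SU(2)$ connections.

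\begin{prob}
Abelian flat connections cannot be avoided. They give $Z$ a boundary component diffeomorphic to $Y$, so the index theorem for families over $Z$ has a boundary term.
\end{prob}

We show that this term is the end-periodic index in the definition of $\lSW$.

\subsection{Outline}
In \S\ref{sec:Prelim} we set up the equations and their perturbations. In \S\ref{sec:Gluing} we prove the gluing theorem that we need. We cannot quote \cite{FL3}, which excludes flat connections and defers injectivity and surjectivity, but for a single instanton the methods of \cite[\S7]{DK} and \cite{DonFloer} suffice. The two cobordisms are treated in \S\ref{sec:Cobordisms} and the index calculations in \S\ref{sec:Index}. The proof is completed in \S\ref{sec:Completion}.

\section{Preliminaries}
\label{sec:Prelim}

\subsection{The invariants}
Fix a metric and a spin structure on an admissible manifold $X$, with spinor bundles $W^\pm$ and Clifford map $\rho$. Represent the generator of $H^1(X;\ZZ)$ by a smooth map $\tau:X\to\RR/\ZZ$. We choose $\tau$ so that $Y=\tau^{-1}(0)$ is a connected regular level and $\tau$ restricts to a diffeomorphism on an embedded circle $\gamma$. The lift of $\tau$ defines subsets $\tX_{[a,b]}$ and halves $\tX_\pm$ of $\tX$. Choose a compact, connected spin manifold $Q$ with $\partial Q=Y=\partial\tX_-$ and put $X_+=Q\cup\tX_+$.

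Let $\CC_z$ be the flat line bundle with holonomy $z\in\CC^*$. Admissibility gives $H^\bullet(X;\CC_z)=0$ for $z\neq1$. For an elliptic operator $P$ on $X$, let $P_z$ be its twist by $\CC_z$. If $P_z$ is invertible whenever $|z|=1$, then $P$ is invertible on $\tX$ and its elliptic extensions to $X_+$ are Fredholm \cite{Taubes}. We denote the index by $\ind_+P$.

Given an imaginary one-form $\vartheta$, let $D$ be the spin Dirac operator plus $\rho(\vartheta)$. Consider the Seiberg-Witten equations
$$
d^+b=\rho^{-1}(\phi\otimes\phi^*)_0,\qquad (D+\rho(b))\phi=0 .
$$

\begin{thm}\cite{MRS}
\label{thm:MRS}
For an open, dense set of forms $\vartheta$, the operators $D_z$ with $|z|=1$ are invertible, and the solutions with $\phi\neq0$ are regular and finite in number modulo gauge. Let $\Nsw$ be their signed count and put $w=\ind_+D+\sigma(Q)/8$. Then $w$ is independent of $Y$ and $Q$, and
$$
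\lSW(X)=\Nsw-w
$$
is independent of the metric and of $\vartheta$. Modulo two, it equals $\Roh(X)$ up to sign.
\end{thm}

The abelian flat connections are isolated from the irreducible ones (see \S\ref{subsec:Equations}). The number $4\lFO(X)$ is the signed count of irreducible solutions to a generic small perturbation of $F_A^+=0$ on the trivial $\SU(2)$ bundle \cite{FO}, \cite{RS1}.

Choose a framing of $Y$ compatible with its spin structure. Together with the unit normal it gives a framing $\theta$ of $TX$ near $Y$. Put
$$
k_j=\dim\Ker\bigl(H_j(Y;\QQ)\to H_j(\tX_+;\QQ)\bigr),\qquad j=1,2 .
$$

\begin{defn}
A constant is \emph{universal} if it is independent of $X$ and of all choices. A quantity is \emph{elementary} if it is an affine function, with universal coefficients, of the signature $\sigma(Q)$, the Euler characteristic $e(Q)$, the relative Pontryagin number $p_1(Q,\theta)$, and $k_1,k_2$. We write $a\equiv b$ if $a-b$ is elementary. In such congruences, $\pm$ denotes a universal sign.
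\end{defn}

The elementary terms will drop out in \S\ref{sec:Completion}, so we do not evaluate them.

\subsection{The perturbed equations}
\label{subsec:Equations}
Let $E$ be an $\SU(n)$ bundle, $n=2$ or $3$, with $c_2(E)=\kappa$. We use $L^2_k$ configurations with $k$ large, and we regard an $\SU(2)$ connection also as an $\SU(3)$ connection on $E\oplus\CC$. A configuration is \emph{framed} if it is equipped with a frame of $E$ at a base point $x_0\in\gamma$. A solution is \emph{regular} if the linearization of the equations there is surjective.

An abelian flat connection is a sum of bundles $\CC_z$, so it is a regular solution of $F_A^+=0$. The framed ones form a copy of $\SU(n)$, which has the expected dimension. Hence they form a component of the framed moduli space for $\kappa=0$.

We use holonomy perturbations as in \cite{DonOrient} and \cite[\S3]{Kr}. A \emph{loop family} is a submersion $q:S^1\times B\to X\setminus\gamma$, where $B\subset X\setminus\gamma$ is a closed ball and $q(1,b)=b$. Holonomy defines a section $\Hol_q(A)$ of $\End E$ over $B$. Let $\Pi$ be the real span of the maps
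$$
A\mapsto\sk\bigl(\omega\otimes[\Hol_q(A),\Hol_{q'}(A)]\bigr),
$$
where $q,q'$ are based on the same ball $B$, the complex self-dual form $\omega$ is supported in $B$, and $\sk$ denotes the skew-Hermitian part. Every $\pi\in\Pi$ vanishes on abelian connections. If $A$ preserves a splitting $E'\oplus L$ with $L$ of rank one, then $\pi(A)$ takes values in $\mathfrak{su}(E')$.

Choose loop families $q_i$, based on one ball $B_0$, which generate $\pi_1(X)$. Let $\chi(A)$ be a smooth cutoff function of $\sum_{i,j}\|[\Hol_{q_i}(A),\Hol_{q_j}(A)]\|^2_{L^2}$ which vanishes near zero and equals one near the values taken on non-abelian flat $\SU(3)$ connections. Put $\chi'(\Phi)=\arctan\|\Phi\|^2_{L^2(B_0)}$. For small $\pi,\pi'\in\Pi$, the \emph{instanton equation} is
\begin{equation}
\label{eq:ASD}
F_A^+=\chi(A)\pi(A).
\end{equation}
The \emph{$\PU(2)$ monopole equations}, for $n=2$ and $\Phi\in\Gamma(W^+\otimes E)$, are
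\begin{equation}
\label{eq:PT}
F_A^+-\rho^{-1}(\Phi\otimes\Phi^*)_{00}=\chi(A)\pi(A)+\chi'(\Phi)\pi'(A),\qquad D_A\Phi=0 .
\end{equation}
We write either system as $\fS=0$.

For small $\pi$, equation \eqref{eq:ASD} has no solutions with $\kappa<0$. Since $H^2(X;\ZZ)=0$, reducible connections occur only for $\kappa=0$. The non-abelian, reducible $\SU(3)$ solutions preserve a splitting $E'\oplus L$ with $E'$ irreducible and $L$ flat; we say that they have \emph{type $\U(2)$}. By unique continuation, a reducible solution of \eqref{eq:PT} with $\Phi\neq0$ has $\Phi$ in one summand. After rescaling $\Phi$, these are the Seiberg-Witten monopoles counted by $\Nsw$.

\begin{lem}
\label{lem:Perturb}
Let $A$ be a smooth connection.
\begin{enumerate}
\item If $A$ is irreducible, the forms $\pi(A)$ are dense in $L^2(\Lambda^+\otimes\mathfrak{su}(E))$. If $A$ has type $\U(2)$, they are dense in $L^2(\Lambda^+\otimes\mathfrak{su}(E'))$.
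\item Suppose $E=E'\oplus L$, where the summands are irreducible and non-isomorphic as bundles with connection. Let $a$ be an off-diagonal one-form not in the range of $d_A$, and let $v\neq0$ be an off-diagonal self-dual form. Then some $\pi\in\Pi$ has $\pi(A)=0$ and $((D\pi)_Aa,v)_{L^2}\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The holonomies at a point $b\notin\gamma$ span $\End E_b$ in the irreducible case, and $\End E'_b\oplus\End L_b$ otherwise. This gives (1).

For (2), choose $b$ with $v(b)\neq0$. Extend holonomy linearly to the algebra of complex combinations of loops at $b$, and let $J$ be its kernel. The derivative $\delta$ of holonomy in the direction $a$ is a derivation with values in the off-diagonal endomorphisms. If $\delta(J)=0$, it descends to a semisimple algebra and is inner, so $a$ is in the range of $d_A$. Hence $\delta(J)$ is a non-zero bimodule, and contains $\Hom(L,E')_b$ or $\Hom(E',L)_b$.

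Choose $c\in J$ with $\delta c$ in this summand, and $\omega$ with $\langle\sk(\omega\otimes\delta c),v\rangle\neq0$ at $b$. Choose $c'$ whose holonomy is the projection onto $L_b$. Thicken the loops to families, and let the coefficients vary with the base point so that these two holonomy conditions on $c,c'$ persist. Then $\pi=\sk(\omega\otimes[\Hol_c,\Hol_{c'}])$ has the required properties when $\omega$ is supported near $b$.
\end{proof}

\subsection{Compactness and transversality}
The right-hand sides of \eqref{eq:ASD} and \eqref{eq:PT} are bounded in $L^\infty$. The maximum principle therefore bounds $\Phi$ and $F_A^+$ pointwise, and $\kappa$ is bounded below. The Uhlenbeck compactness theorem holds in the following form (see \cite{FL1} for the spinor and \cite[\S3]{Kr} for the holonomy terms). A sequence of solutions has a subsequence converging modulo gauge, in $L^q_{1,\mathrm{loc}}$ for all $q$ and away from a finite set, to a solution of the same equations. Energy $8\pi^2$ is lost for each unit by which $\kappa$ drops. The perturbations pass to the limit because almost every loop in a family misses the finite set. Solutions are smooth in a suitable gauge.

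Let $\Sigma\subset\SU(3)$ be the set of matrices, other than the identity, with eigenvalue one. That eigenvalue is then simple, so $\Sigma$ is a smooth hypersurface.

\begin{prop}
\label{prop:Transverse}
For generic $\vartheta$ there are arbitrarily small $\pi,\pi'$ with the following properties.
\begin{enumerate}
\item The framed $\SU(3)$ solutions of \eqref{eq:ASD} with $\kappa=0$ are regular. On the non-abelian ones, $\Hol_\gamma$ misses the identity and is transverse to $\Sigma$.
\item The operator $D_\alpha$ is invertible for every $\SU(2)$ solution $\alpha$ of \eqref{eq:ASD} with $\kappa=0$.
\item The only solutions of \eqref{eq:PT} with $\kappa\le0$ and $\Phi\ne0$ are the Seiberg-Witten monopoles. They are regular as solutions of \eqref{eq:PT} and have $\Hol_\gamma\neq1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\vartheta$ as in Theorem \ref{thm:MRS}, with $d\vartheta\neq0$ on a dense set. Adding a small multiple of $i\,d\tau$ to $\vartheta$ shifts the holonomies of the Seiberg-Witten monopoles, so we may assume that these are non-trivial.

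We claim that if $D_A\Phi=0$ and $\Phi\not\equiv0$, then the bundle map $a\mapsto\rho(a)\Phi$ from $\Lambda^1\otimes\mathfrak{su}(E)$ to $W^-\otimes E$ is surjective on a dense set. The bundle $W^+\otimes E$ has a real structure. At a point, write $\Phi=\Phi_1+i\Phi_2$ with $\Phi_j$ quaternions. Then $\psi_1+i\psi_2$ is orthogonal to the image if and only if $\Phi_1\xi\bar\psi_1+\Phi_2\xi\bar\psi_2=0$ for all imaginary quaternions $\xi$. If the $\Phi_j$ are non-zero and $\psi\ne0$, this makes $\xi^{-1}\Phi_1^{-1}\Phi_2\xi$ independent of $\xi$, so $\Phi_1^{-1}\Phi_2$ is real. Thus surjectivity fails only where $\Phi$ is a real spinor times a phase $e^{is}$. If this happened on an open set, the imaginary part of the Dirac equation would give $\vartheta=-i\,ds$ there. This proves the claim.

We now apply the Sard-Smale theorem repeatedly. At each stage the relevant solution set is compact, so a finite-dimensional subspace of $\Pi$ suffices, and the conditions already achieved are open.

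By Lemma \ref{lem:Perturb}(1) and $b^+(X)=0$, the solutions of type $\U(2)$ can be made a regular one-manifold in their stratum, with $\Hol_\gamma$ in general position. Their off-diagonal deformation complex is complex linear, has index zero, and has $H^0=0$. By Lemma \ref{lem:Perturb}(2), the pairs consisting of a solution and a complex line in its $H^1$ generically form a manifold of dimension $1-2$, so there are none. These solutions are now regular and isolated from the irreducible ones. Lemma \ref{lem:Perturb}(1) makes the latter regular, with holonomy outside $\Sigma\cup\{1\}$. This gives (1). By the claim and Lemma \ref{lem:Perturb}(1), the pairs consisting of an irreducible $\SU(2)$ solution $\alpha$ and a line in $\Ker D_\alpha$ generically have dimension $-2$. This gives (2).

At a Seiberg-Witten monopole, the off-diagonal complex again has index zero. By unique continuation, a non-zero class in $H^1$ has one-form component outside the range of $d_A$. By the claim, a non-zero class in $H^2$ has non-zero two-form component. So Lemma \ref{lem:Perturb}(2), applied to $\pi'$, gives regularity as before. Finally, the irreducible monopoles with $\Phi\neq0$ have expected dimension $6\kappa-1$ modulo $S^1$. The claim and Lemma \ref{lem:Perturb}(1) remove them for $\kappa\le0$, by induction starting from the lowest value of $\kappa$.
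\end{proof}

\section{Gluing one instanton}
\label{sec:Gluing}

\subsection{Gluing data and splicing}
Let $R$ be a compact component of regular framed solutions with $\kappa=0$. Let $K\subset X\setminus\{x_0\}$ be a compact domain with a framing of $TX$. We assume that either $R$ is the abelian component for \eqref{eq:ASD}, or $K$ is a small ball centered on $\gamma$ and disjoint from all the loop families used. In the first case the perturbation vanishes on all configurations considered below. In the second it is supported, and determined, away from $K$.

A \emph{gluing datum} $t\in\Gl$ consists of a background $(A_0,\Phi_0)\in R$, a center $y\in K$, an isometric embedding $\iota:\CC^2\to E_y$ modulo scalars, and a scale $\lambda\in(0,\lambda_0)$. For the instanton equation all spinors are omitted. The parameters $(y,\iota,\lambda)$ describe all framed $\SU(n)$ instantons of charge one on $\RR^4$ \cite{AHS}.

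Put $A_0$ in radial gauge at $y$, and the instanton in radial gauge at infinity. Cutting both off at radius $\sqrt\lambda$, together with $\Phi_0$, gives a spliced configuration $\Psi'(t)=(A',\Phi')$ with $\kappa=1$, as in \cite[\S3]{FL3}.

Set $r=(\operatorname{dist}(\cdot,y)^2+\lambda^2)^{1/2}$, $p=7/2$, $\delta=1/20$, and
$$
\|u\|_k=\lambda^{-\delta}\sum_{i\le k}\bigl\|r^{2-k+i+\delta-4/p}\,\nabla_{A'}^iu\bigr\|_{L^p},\qquad k=0,1,2 .
$$
We use $k=2$ for gauge parameters, $k=1$ for fields, and $k=0$ for equations. Finite-dimensional variables attached to the background are also weighted by $\lambda^{-\delta}$. The Sobolev and trace inequalities on dyadic annuli, together with $\lambda\le r$, give
\begin{equation}
\label{eq:Sobolev}
\|uv\|_0\le C\|u\|_1\|v\|_1,\qquad \sup|u|\le C\|u\|_2,\qquad \int_\gamma|u|\le C\|u\|_1,
\end{equation}
with $C$ independent of $t$.

\subsection{Linear theory}
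Let $T_0$ be an operator of Dirac type coupled to the background. We allow bounded terms of order zero, and compact terms supported away from $y$. Let $T_\infty$ be the corresponding operator on $\RR^4$ coupled to the instanton, acting on sections with decay rate $1+\delta$. Let $T$ be the operator for the spliced configuration.

\begin{lem}
\label{lem:Linear}
Suppose that $T_0$ and $T_\infty$ are made invertible by adjoining finitely many variables and constraints, compactly supported in $X\setminus\{y\}$ and $\RR^4$ respectively. Then, for small $\lambda$, the same additions make $T$ invertible from $\|\cdot\|_1$ to $\|\cdot\|_0$. The bound for the inverse and the range of $\lambda$ depend only on bounds for the two given inverses and on the data near $y$.
\end{lem}

\begin{proof}
A flat Dirac operator in dimension four has no homogeneous solutions with decay rate in $(0,3)$. Hence $T_0$ remains invertible in the weighted norms on $X\setminus\{y\}$ \cite{LM}. Let $G_0,G_\infty$ be the two inverses and let $\beta$ be the characteristic function of $\{r\geq\sqrt\lambda\}$. Take logarithmic cutoffs $\beta_0,\beta_\infty$, equal to one on the supports of $\beta$ and $1-\beta$, and supported in $\{r\ge\lambda^{3/4}\}$ and $\{r\le\lambda^{1/4}\}$ respectively. Then $r|d\beta_0|+r|d\beta_\infty|\le C/|\log\lambda|$. On these supports, $T$ differs from $T_0$ or $T_\infty$ by $o(1)$ in operator norm. So $\beta_0G_0\beta+\beta_\infty G_\infty(1-\beta)$ is a right inverse up to $o(1)$. Interchanging the cutoffs gives a left inverse up to $o(1)$.
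\end{proof}

The lemma holds equally for $p=2$ and for bundles and instantons of higher rank. Invertibility does not depend on $p$.

We recall the operators $T_\infty$ that occur. The deformation operator on $\mathfrak{su}(E)$ is surjective, and its kernel is the tangent space to the framed instanton moduli space. The Dirac operator on $W^+\otimes E$ is injective, with cokernel a complex line. For monopoles, cutting off this cokernel at radius comparable to $\lambda$ defines the \emph{obstruction bundle} $\Xi\to\Gl$. For instantons we put $\Xi=0$.

To fix the gauge, let $c\in\mathfrak{su}(n)$ denote the variation of the frame at $x_0$. Extend it by radial parallel transport and multiply by a bump function $\varrho\geq0$ near $x_0$. We impose
\begin{equation}
\label{eq:Gauge}
d_{A'}^*a+\varrho c=0 .
\end{equation}
Composing with the infinitesimal gauge action gives $u\mapsto d_{A'}^*d_{A'}u+\varrho\,u(x_0)$. On the background this operator is invertible when $\varrho$ is small, since the second term is positive on parallel sections. The proof of Lemma \ref{lem:Linear} shows that it is uniformly invertible from $\|\cdot\|_2$ to $\|\cdot\|_0$ on spliced connections, because $0<\delta<2$.

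\subsection{The gluing theorem}
\begin{thm}
\label{thm:Gluing}
For small $\lambda_0$ there is a smooth embedding $\Psi$ of $\Gl$ in the space of framed configurations modulo gauge, equivariant for $\SU(n)$ and $S^1$, with the following properties.
\begin{enumerate}
\item $\Psi(t)=\Psi'(t)+b(t)$, where $\|b\|_1=O(\lambda^{1/3})$. The same bound holds for the derivatives of $b$ along $\lambda\partial_y$, $\lambda\partial_\lambda$, and unit vectors in the directions of $R$ and $\iota$.
\item The image of $\Psi$ is cut out transversely, near itself, by the condition $\fS\in\Xi$. In particular, $\fS\circ\Psi$ is a section of $\Xi$.
\item A sequence of solutions with $\kappa=1$ whose Uhlenbeck limit lies in $R\times\operatorname{int}K$ is eventually in the image of $\Psi$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Existence.} Let $T$ be the linearization of $\fS$ together with \eqref{eq:Gauge}. Then $T_0$ is surjective, with kernel $TR$. Let $S_t$ be the space of variations which satisfy \eqref{eq:Gauge} and are orthogonal to the cut-off kernels of $T_0$ and $T_\infty$. By Lemma \ref{lem:Linear}, the linearization of $\fS$ is uniformly invertible from $S_t$ to the target modulo $\Xi_t$.

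The error $\fS(\Psi'(t))$ is supported where $r\le C\sqrt\lambda$. It is bounded, apart from a term $O(\lambda^{-1/2})$ caused by cutting off $\Phi_0$. Hence its norm is $O(\lambda^{(1-\delta)/2})$, and so are the norms of its derivatives in the directions listed in (1). By \eqref{eq:Sobolev}, the second derivative of $\fS$ is uniformly bounded. The implicit function theorem gives a solution $b(t)\in S_t$ of $\fS\in\Xi_t$, unique in a ball of fixed radius, with $\|b\|_1=O(\lambda^{(1-\delta)/2})$. Differentiating the equation in $t$ costs at most a factor $\lambda^{-\delta}$. This proves (1), and equivariance follows from uniqueness.

\emph{Local charts.} Rescale lengths in $R$ by $\lambda^{-\delta}$. Then $\Psi'$ has uniformly bounded first and second derivatives in $\|\cdot\|_1$. Modulo gauge directions, its first derivative agrees up to $o(1)$ with the spliced kernels of $T_0$ and $T_\infty$. Hence the map
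$$
(t,u,b)\mapsto e^u(\Psi'(t)+b),\qquad b\in S_t,
$$
has uniformly invertible derivative at $(t_0,0,0)$. It is therefore a diffeomorphism from a ball of fixed radius onto a set containing a $\|\cdot\|_1$-ball of fixed radius about $\Psi'(t_0)$. This shows that $\Psi$ is an immersion and proves (2) locally.

\emph{Injectivity.} Suppose $\Psi(t)$ and $\Psi(t')$ are gauge equivalent along a sequence with $\lambda\to0$. Comparing curvature densities gives $\lambda'/\lambda\to1$ and $\operatorname{dist}(y,y')=o(\lambda)$. By compactness, restriction to the complement of a small fixed ball is an embedding on $R$. So (1) shows that the backgrounds are at distance $O(\lambda^{1/3})=o(\lambda^\delta)$. Integrate the equation for the gauge transformation from $x_0$ across the neck, where the connection matrices are $O(r+\lambda^2r^{-3})$ apart from $b$. This shows that $\iota'-\iota\to0$ and, by Hardy's inequality, that the gauge transformation tends to the identity in $\|\cdot\|_2$. Both points then lie in one local chart, so $t=t'$.

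\emph{Surjectivity.} It suffices to show that the given solutions $(A,\Phi)$ are within $o(1)$ of spliced configurations in $\|\cdot\|_1$. Rescaling at a point $y$ of maximal curvature produces a non-trivial instanton in the limit. Since only $8\pi^2$ is lost, it has charge one, with scale $\lambda$ say, and no energy remains in the neck.

On the neck the perturbation vanishes and $\Phi$, $F_A^+$ are bounded. Let $\mathcal E(s)$ be the energy in $\{\lambda e^s\le r\le e^{-s}\}$. The Chern-Simons inequality on $S^3$ \cite[\S7.3]{DK} gives
$$
\mathcal E\le-\tfrac13\mathcal E'+Ce^{-4s}
$$
for $s$ larger than a fixed constant, where the last term accounts for $F_A^+$. Hence $\mathcal E(s)\le Ce^{-2s}$. Apply interior estimates and extend a gauge radially from the sphere $r=\sqrt\lambda$. On the neck we obtain
\begin{equation}
\label{eq:Neck}
|A|+r|\nabla A|\le C(1+\lambda r^{-2}),\qquad |\Phi|+r|\nabla\Phi|\le C .
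\end{equation}
Cut $(A,\Phi)$ off at radius $\sqrt\lambda$. Since $p<4$, the resulting configuration with $\kappa=0$ converges in $L^p_1$ to a point of $R$. Its error has $L^p$ norm $O(\lambda^{2/p-1/2})=O(\lambda^{1/14})$. By regularity it lies, modulo gauge, within $O(\lambda^{1/14})$ in $L^p_1$ of some $(A_0,\Phi_0)\in R$. This distance is $o(1)$ in $\|\cdot\|_1$, because $\delta<1/14$.

The transition from the neck gauge to the radial gauge of $A_0$ is bounded in $L^p_2$. It can therefore be replaced by its value at $y$ on $\{r\le\sqrt\lambda\}$, at a cost $o(1)$; this fixes $\iota$. On $\{r\le N\lambda\}$ the rescaled solutions converge to the instanton. By \eqref{eq:Neck}, the region $\{N\lambda\le r\le2\sqrt\lambda\}$ contributes $O(N^{\delta-1})+o(1)$. Letting $N\to\infty$ proves (3).
\end{proof}

We orient the determinant lines for $\kappa=0$ using the generator of $H^1(X)$, and those for $\kappa=1$ by adding an instanton \cite{DonOrient}. Complex summands have their complex orientations. The chart $\Gl$, relative to $\Xi$, is then oriented as the product of $R$ and the instanton parameters, up to a universal sign.

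In the gauge at infinity, the holonomy of the unit instanton along a line with offset $v\in\RR^3=\operatorname{Im}\mathbb H$ is
$$
h(v)=-\exp\bigl(\pi v/\sqrt{1+|v|^2}\bigr).
$$
This is a diffeomorphism $\RR^3\to\SU(2)\setminus\{1\}$, with $h(\infty)=1$. Let $v$ be the offset of $\gamma$ from $y$, in units of $\lambda$. Theorem \ref{thm:Gluing}(1) and \eqref{eq:Sobolev} give the following.

\begin{lem}
\label{lem:Holonomy}
As $\lambda\to0$, the holonomy $\Hol_\gamma\Psi(t)$ is uniformly approximated by that of $A_0$ with the factor $h(v)$, acting on $\iota(\CC^2)$, inserted at $y$. The approximation includes first derivatives in the directions of $R$ and $\iota$, and in $v$ when $v$ is bounded.
\end{lem}

\section{The two cobordisms}
\label{sec:Cobordisms}

\subsection{The cut-down moduli spaces and their ends}
Let $\cs(A)\in\RR/\ZZ$ be the Chern-Simons invariant averaged over the levels of $\tau$. With a suitable sign for the invariant of $A|_Y$, it is
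$$
\cs(A)=\operatorname{CS}(A|_Y)+\int_{X\setminus Y}\tau\,c_2(A),\qquad 0<\tau<1 .
$$
It represents the slant product of the universal class $c_2$ with $[Y]$, up to sign. It vanishes on abelian flat connections, and it tends to $\cs(A_0)+\tau(y)$ when an instanton bubbles off at $y$.

Take $\kappa=1$ and impose the conditions
\begin{equation}
\label{eq:Cut}
\Hol_\gamma(A)=1,\qquad \cs(A)=0 .
\end{equation}
We obtain three moduli spaces: $Z$ for $\SU(2)$ instantons, $M_3$ for $\SU(3)$ instantons, and $M_1$ for $\PU(2)$ monopoles modulo $S^1$. Their expected dimensions are $8-4=4$, $12-9=3$, and $5-4=1$.

The space $Z$ is the zero-section locus in $M_1$, and it is also the reducible locus in $M_3$. Indeed, the summand $L$ of a reducible solution is flat, so \eqref{eq:Cut} makes it trivial. Moreover, two $\SU(2)$ connections which are equivalent under a $\U(2)$ gauge transformation are equivalent under an $\SU(2)$ gauge transformation.

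Consider an ideal limit $(A_0,\Phi_0,y)$ of one of these spaces. By Proposition \ref{prop:Transverse} the background has $\kappa=0$. If $y\notin\gamma$ then $\Hol_\gamma(A_0)=1$, so $A_0$ is trivial. Thus either $A_0$ is abelian and flat, in which case $y\in Y$, or $y\in\gamma$. Monopoles with $\Phi\neq0$ cannot converge to a limit with $\Phi_0=0$. Otherwise the $L^2$-normalized spinors, which are uniformly bounded by the Bochner formula, would converge to a non-zero element of $\Ker D_{A_0}$. Hence Theorem \ref{thm:Gluing} describes all the ends.

Lemma \ref{lem:Holonomy} shows that the equation $\Hol_\gamma=1$ is transverse on each chart. For a non-abelian $\SU(3)$ background this uses transversality to $\Sigma$, which is the set swept out by the factors $h(v)$. Far out on each end, we change $\cs$ by a uniformly small amount so that it equals $\tau(y)$ plus its value on the limiting background. We then truncate at a small scale $\lambda$. The three spaces become compact, with the following boundary components.

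\begin{enumerate}
\item[(a)] \emph{Abelian flat background.} For each $y\in Y$ and each $\iota$, exactly one background holonomy cancels the holonomy of the instanton. The solution is reducible, by equivariance. We obtain a component $Y$ of $\partial Z$. In the frame of the instanton, the background holonomy is a map $f:Y\to\SU(2)$ close to $h(v)^{-1}$. It has degree $\pm1$, since $\gamma$ meets $Y$ once.

\item[(b)] \emph{Irreducible $\SU(2)$ background $\alpha$.} The plane $\iota(\CC^2)$ must be the non-trivial summand. Each $\iota\in\SO(3)$ determines one $v$. We obtain a component $T_\alpha\cong\SO(3)$ of $\partial Z$.

\item[(c)] \emph{Background of type $\U(2)$ for which $\Hol_\gamma$ has eigenvalue one on $E'$.} The plane is spanned by $L$ and the other eigenline in $E'$, and again $\iota\in\SO(3)$ determines $v$. The stabilizer of the background acts on this plane with weights $(1,-2)$. The quotient is a two-sphere of irreducible solutions in $\partial M_3$.

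\item[(d)] \emph{Seiberg-Witten background.} The quotient of $\SO(3)$ by the stabilizer is again a two-sphere, on which $\partial M_1$ is the zero locus of a section of $\Xi$. Lift $\iota$ to $\SU(2)$, over which $\Xi$ is trivial. The stabilizer consists of the pairs $(\operatorname{diag}(e^{is},e^{-is}),e^{-is})$ in $\SU(2)\times S^1$. It acts on $\SU(2)$ by the Hopf action and on $\Xi$ with weight $-1$. So $\Xi$ has degree $\pm1$ on the sphere.
\end{enumerate}

Irreducible $\SU(3)$ backgrounds give no ends, as their holonomy is not in $\Sigma\cup\{1\}$. The signs in (a) are universal. The sign in (d) is a universal multiple of the sign of the monopole, since the off-diagonal deformation complex is complex linear.

The space $Z$ is regular near its boundary, and contains no reducible $\SU(2)$ connections. A small abstract perturbation of its defining Fredholm section, supported away from the boundary, makes it a compact, oriented four-manifold. We extend this perturbation to the two larger configuration spaces.

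\subsection{Characteristic numbers of $Z$}
For $\kappa=1$, the spin Dirac operator on the real part of $W^+\otimes E$ has index $-1$. The element $-1$ of the gauge group therefore reverses its determinant line. Dividing by the subgroup which preserves the orientation of that line, we obtain a universal $\SU(2)$ bundle $\EE\to Z\times X$. By excision, over $\partial Z$ this is the bundle in which the instanton is held fixed and the background is rotated. Transporting the frame of the instanton along $\gamma$ by the background connection trivializes $\EE_{x_0}$ over $\partial Z$. Put
$$
I=c_2(\EE_{x_0})[Z,\partial Z].
$$

Let $\sD=(d^*,\sqrt2\,d^+)$, acting on complex one-forms. For small $\eps>0$, define
$$
P_1=D,\qquad P_2=(e^{\eps\tau}\sD e^{-\eps\tau})^* .
$$
Up to terms of order zero, $P_m$ is the Dirac operator coupled to a bundle $V_m$ of rank $m$, namely $V_1=\CC$ and $V_2=W^+$. The operators $(P_m)_z$ are invertible for $|z|=1$. For $m=2$ this holds because $\sD_z$ is holomorphic in $z$ and invertible on the unit circle except at $z=1$.

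By Lemma \ref{lem:Linear}, the operator $P_m$ coupled to $\EE$ is injective over $\partial Z$. Its cokernel is the fiber of $V_m$ at $y$, which the framing identifies with $\CC^m$. On $T_\alpha$ and for $m=2$, we use here the adjoint of the off-diagonal linearization of \eqref{eq:ASD}. This is a compact perturbation of $P_2$ which is invertible on the background. We obtain relative classes and numbers
$$
\xi_m=\ind(P_m\otimes\EE)+\CC^m\in K(Z,\partial Z),\qquad a_m=\ch_2(\xi_m)[Z,\partial Z].
$$
By the index theorem for families, $c_1(\xi_m)$ has zero image in $H^2(Z;\QQ)$. So its square vanishes and $\ch_2(\xi_m)=c_2(-\xi_m)$.

\subsection{The $\PU(2)$-monopole cobordism}
Both cobordisms have the same form near $Z$. The configuration space is the quotient by $S^1$ of a complex Hilbert bundle over the stratum containing $Z$, and the normal linearization of the equations is a family $\sN$ of complex Fredholm operators. We blow up as in \cite{KM}: write the normal variable in polar coordinates and divide the normal equations by the radius. This gives a Fredholm section on a manifold with boundary, with compact zero locus. Since $\sN$ is injective over $\partial Z$, there are no zeros near $\partial Z$.

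After a generic perturbation we obtain a compact, oriented manifold. Its boundary consists of the ends (c) or (d) and a \emph{link} $J$, the zero locus of a perturbation of $\sN$ in the projectivized normal bundle. If $H$ is the hyperplane class, the Porteous formula gives
\begin{equation}
\label{eq:Porteous}
\int_JH^{1+\operatorname{rank}\ind\sN}=c_2(-\ind\sN)[Z,\partial Z].
\end{equation}
For $M_1$ we have $\sN=D_A$, of index $-1$. Counting the boundary points of the resulting one-manifold, by (d) and \eqref{eq:Porteous}, proves the following.

\begin{prop}
\label{prop:Monopole}
We have $a_1=\pm\Nsw$, with a universal sign.
\end{prop}

\subsection{The $\SU(3)$-instanton cobordism}
\begin{prop}
\label{prop:SU3}
We have $I-a_2\equiv\pm4\lFO(X)$.
\end{prop}

\begin{proof}
Up to compact terms, $\sN$ is now $\sD\otimes\EE$ together with the derivative of $\Hol_\gamma$, which takes values in $\EE_{x_0}$. It has index zero. It is invertible over $\partial Z$, because $\Hol_\gamma=1$ is transverse on the $\SU(3)$ charts. Let $\zeta\in K(Z,\partial Z)$ be its index class.

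\emph{Step 1: the cobordism.} Let $\nu$ be the slant product with $[X]$ of the rational class $c_3$ of the universal $\PU(3)$ bundle. It has degree two and is defined on the blown-up configuration space, so it integrates to zero over the boundary of the three-manifold.

On $J$, and on each sphere (c), let $x$ be the rational class corresponding to the weight-one character of the stabilizer $\operatorname{diag}(e^{is},e^{is},e^{-2is})$. Suppose the charge is carried by a rank-two summand with first Chern class $c$. The $[X]$ component of the Chern character is then $-e^{c/2}$ up to this degree, so $\nu=-c$. On $J$ we have $c=2x$ and $H=\pm3x$, whence $\nu=\pm\frac23H$. On a sphere (c) we have $c=-x$, and $3x$ is the Euler class of $\SO(3)\to S^2$ up to sign, whence $\int\nu=\pm\frac23$.

The last sign is a universal multiple of the sign with which an eigenvalue of $\Hol_\gamma|_{E'}$ crosses $1$ along the oriented one-manifold of solutions of type $\U(2)$. Indeed, the local model depends only on the other eigenvalue, which ranges over the connected set $S^1\setminus\{1\}$. The signed number of crossings is the degree of $\det\Hol_\gamma|_{E'}$ on that one-manifold. The points where this determinant equals $1$ are the irreducible $\SU(2)$ solutions, so the degree is $\pm4\lFO(X)$. As before $c_1(\zeta)^2=0$, and \eqref{eq:Porteous} yields
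$$
\ch_2(\zeta)[Z,\partial Z]=\pm4\lFO(X).
$$

\emph{Step 2: comparison of boundary trivializations.} The classes $\zeta$ and $-\xi_2-(\EE_{x_0}-\CC^2)$ have the same image in $K(Z)$. They differ by the coboundary of a class in $K^{-1}(\partial Z)$. It suffices to show that this class has universal degree on $Y$ and degree zero on each $T_\alpha$.

Let $T$ be the off-diagonal part of the framed linearization, including \eqref{eq:Gauge}. Its index class is $\ind(\sD\otimes\EE)+\EE_{x_0}$. Over $\partial Z$ it is surjective, and the normal deformation complex reduces to the exact sequence
\begin{equation}
\label{eq:Finite}
0\to\EE_{x_0}\to\Ker T\to\EE_{x_0}\to0 .
\end{equation}
The maps are rotation of the frame and the derivative of holonomy. Lemma \ref{lem:Linear} identifies $\Ker T$ with $\Ker T_0\oplus\CC^2$. By Theorem \ref{thm:Gluing}(1), this identification is homotopic to the one given by the derivative of $\Psi$. By Lemma \ref{lem:Holonomy}, we may therefore replace \eqref{eq:Finite} by the corresponding sequence for the holonomy model on $\Gl$.

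On $T_\alpha$, the space $\Ker T_0$ is identified with $\EE_{x_0}$ by the variable $c$, and this remains so as $\varrho$ is deformed to zero. The sequence \eqref{eq:Finite} then reduces to the isomorphism $h(v)-1$. This is homotopic to a constant because $\SU(2)\setminus\{1\}$ is contractible. So the degree on $T_\alpha$ is zero.

On $Y$, trivialize $\Ker T_0$ by the variation of the background holonomy. The model sequence is then the pullback by $f$ of a fixed exact sequence over $\SU(2)$, so its degree is universal. To reach the trivialization defining $\xi_2$, we conjugate by $e^{\eps\tau}$, trivialize $\Ker T_0$ by $c$ instead, and deform $\varrho$ to zero.

It remains to compare these two trivializations for the background $\CC_z$ with $|z|$ close to, but different from, one. The kernel element with $c=1$ is $a=du$, where $u=-\Delta_z^{-1}\varrho$. Its variation of framed holonomy is
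$$
s(z)=\int_\gamma a-(z-1)c=-(z-1)\bigl(1+(\Delta_z^{-1}\varrho)(x_0)\bigr).
$$
Near the unit circle, the only pole of $\Delta_z^{-1}$ is a double pole at $z=1$. The function $(2-z-z^{-1})(\Delta_z^{-1}\varrho)(x_0)$ is holomorphic there and is positive at $z=1$. For small $\varrho$, it follows that $(2-z-z^{-1})(1+(\Delta_z^{-1}\varrho)(x_0))$ has positive real part on a thin annulus. Hence $s$ has the same winding number as $(z^{-1}-1)^{-1}$ on the circle in question. The change of trivialization is obtained by applying $s$ to the rescaled holonomy $f(y)$. Its degree is this winding number times $\deg f$, which is universal.
\end{proof}

\section{Index calculations}
\label{sec:Index}
We first close up the components $T_\alpha$. Join $\alpha$ to the product connection by a path. Since the non-invertible operators have real codimension two, we can keep both background operators invertible along the path by finite-rank perturbations supported away from the instanton. Splicing extends the family, with all three trivializations, over $T_\alpha\times[0,1]$. At the far end the family is constant up to gauge, so we attach a cone. We obtain an oriented orbifold $\hat Z$ with boundary $Y$, and the numbers $a_m$ and $I$ are unchanged.

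Over $Y$ we may deform the family to the following model $\BB\to Y\times X$. The background is a product connection, except for the transition function $f(y)$ across a parallel copy $Y_0$ of $Y$ on its positive side. A cut-off instanton is inserted at $y$ using $\theta$. Give $\BB$ the total connection which is pulled back from $\RR^4$ near the diagonal, is pulled back from $\SU(2)\times[0,1]$ near $Y\times Y_0$, and is trivial elsewhere. Extend it to $\EE\to\hat Z\times X$, constantly near the cone points, and define the Chern-Weil integral
$$
\mathcal L=\int_{\hat Z\times X}\ch_4(\EE)=\frac1{12}\int_{\hat Z\times X}c_2(\EE)^2 .
$$

\subsection{The boundary term in the index theorem}
\begin{prop}
\label{prop:Index}
For $m=1,2$ we have $a_m\equiv m\mathcal L\pm\ind_+P_m$.
\end{prop}

\begin{proof}
Write $P=P_m$ and $V=V_m$. We close up the parameter space in the same way for families on two different four-manifolds, and compare the results.

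\emph{Step 1: a homotopy on $\tX$.} Lift $\BB$ to $Y\times\tX$, using one copy of the instanton and one copy of $Y_0$. The lift is trivialized outside a compact set, and its only non-zero Chern character component of positive degree is $-c_2$. By admissibility,
$$
H^4_c(Y\times\tX;\QQ)=\bigl(H^3(Y)\otimes H^1_c(\tX)\bigr)\oplus H^4_c(\tX).
$$
The first component of $c_2$ is the degree of the holonomy along the lift of $\gamma$, which is zero by \eqref{eq:Cut}. So $\BB$ has the same Chern character as the constant family $\BB_0$ with one fixed instanton. Hence, for some $k\geq1$ and $N$, there is an isomorphism
$$
\BB^{\oplus k}\oplus\CC^N\cong\BB_0^{\oplus k}\oplus\CC^N
$$
equal to the identity outside a compact set. Interpolating the connections gives a family $\mathcal H$ on $\tX$ parameterized by $Y\times[0,1]$. At both ends $P$ is injective with trivialized cokernel, by Lemma \ref{lem:Linear}. Let $a_{\mathcal H}$ be the relative $\ch_2$ of its index, and let $\mathcal L_{\mathcal H}$ be the integral of $\ch_4$.

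For large $n$, the family $\mathcal H$ can be transplanted to the $n$-fold cyclic cover $X_n$ and to the closed manifold
$$
X'=Q\cup\tX_{[-n,n]}\cup(-Q).
$$
Since $P$ is invertible on $\tX$, patching with cutoffs of gradient $O(1/n)$ identifies the index class on $X_n$ with that on $\tX$. On $X'$ it adds $i_+$ copies of the fiber of the bundle over $Q$ and $i_-$ copies of the fiber over $-Q$. Here $i_+=\ind_+P$, and $i_-$ is the index on $\tX_-\cup(-Q)$. Both fibers are trivialized. In each case the relative number is therefore $a_{\mathcal H}$. We may fix $\lambda$ before choosing $n$, because the $L^2$ bounds for the background inverses in Lemma \ref{lem:Linear} are uniform over all covers and all abelian flat unitary bundles.

\emph{Step 2: a closed family on $X$.} Push $\mathcal H$ forward from $X_n$ to $X$. This changes neither the operator nor $\mathcal L_{\mathcal H}$. Its initial family becomes the sum of $\BB^{\oplus k}$ and a trivial bundle, with a constant permutation matrix inserted as transition function across another parallel copy of $Y$. Deform this matrix to the identity through unitary matrices. The background stays flat and abelian, so $P$ stays injective with trivialized cokernel. The form $\ch_4$ vanishes during this deformation, since the connection is locally pulled back from spaces of dimension at most four.

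Attach these homotopies to $\hat Z$, and cone off the final constant family. Because $\hat A(X)\ch(V)=m$ in cohomology, the index theorem for families gives
\begin{equation}
\label{eq:OnX}
ka_m+a_{\mathcal H}=m(k\mathcal L+\mathcal L_{\mathcal H}).
\end{equation}

\emph{Step 3: a closed family on $X'$.} On $X'$ the transition function $f(y)$ can be gauged away, since $Y_0$ separates. The family $\BB$ then extends over $Q'=Q\cup\tX_{[-n,0]}$: for $y\in Q'$, splice an instanton at $y$ into the product bundle with fiber $W_y^+$. Orient $Q'$ so that $\partial Q'=\partial\hat Z$. By Lemma \ref{lem:Linear}, the index class over $Q'$ is $(i_++i_-)W^+-V$. Its trivialization by $\theta$ over $Y$ differs from the one in Step 1 by $f$, acting on $i_-$ copies of $\CC^2$. Writing $c=\ch_2(W^+,\theta)[Q']$, its relative number is
$$
(i_++i_-)c-\ch_2(V,\theta)[Q']\pm i_- .
$$
Close up with $\mathcal H$ and a cone. The restriction of the resulting bundle to a point of $-Q$ has $\ch_2$ equal to $k(c\pm1)$. The index theorem gives
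\begin{multline}
\label{eq:OnXprime}
k\bigl((i_++i_-)c-\ch_2(V,\theta)[Q']\pm i_-\bigr)+a_{\mathcal H}\\
=m(k\mathcal L'+\mathcal L_{\mathcal H})+k(i_++i_-)(c\pm1),
\end{multline}
where $\mathcal L'$ is the integral of $\ch_4$ over $Q'\times X'$. The terms containing $c$ cancel.

Away from the diagonal, the bundle over $Q'\times X'$ is pulled back from $Q'$. Near the diagonal, it is associated to a fixed $\mathrm{Spin}(4)$-equivariant bundle on $\RR^4$. So $\mathcal L'$, like $\ch_2(V,\theta)[Q']$, is a universal combination of the relative Euler and Pontryagin numbers of $Q'$. Since $e(X)=\sigma(X)=0$, these are $e(Q)$ and $p_1(Q,\theta)$, up to the choice of orientation. The index $i_++i_-$ of $P$ on $X'$ is also elementary, so $i_-\equiv-i_+$. Subtracting \eqref{eq:OnXprime} from \eqref{eq:OnX} and dividing by $k$ proves the proposition.
\end{proof}

\subsection{A self-linking number}
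\begin{prop}
\label{prop:Linking}
We have $I\equiv6\mathcal L$.
\end{prop}

\begin{proof}
Take $x_0$ in a collar of $Y$, on the negative side. Let $\omega=c_2(\BB)$, and let $\omega_0$ be the pullback of a bump form of integral one supported near $x_0$. Then $\omega-\omega_0=d\eta$ on $Y\times X$. Indeed, the component in $H^3(Y)\otimes H^1(X)$ vanishes as in Step 1 above, and the component in $H^1(Y)\otimes H^3(X)$ vanishes because $\tau$ is constant on $Y$.

Extend the form $c_2(\EE)$ over the cone on $Y$ as $\omega_0+d(s\eta)$, where $s$ decreases from one to zero. On the resulting closed parameter space, the K\"unneth component in $H^1\otimes H^3(X)$ vanishes. This is because $\cs$ is null-homotopic on $Z$, and coning off connected boundary components adds no first cohomology. Since $H^2(X)=0$, the square of the class is twice its restriction to $x_0$. The cone contributes $\pm\int\eta\wedge(2\omega_0+d\eta)$ to the square and $\pm\int\eta\wedge\omega_0$ to the restriction, with the same sign. Hence
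$$
12\mathcal L-2I=\pm\int_{Y\times X}\eta\wedge d\eta .
$$
This is the self-linking number in $Y\times X$ of the three-cycle
$$
C=\Delta_Y-(\mathrm{pt}\times Y_0)-(Y\times x_0),
$$
pushed off in the direction of increasing $\tau$.

The three components lie at different levels of a collar $Y\times Y\times\RR$. In this collar, $C$ is homologous to the middle K\"unneth part $\Theta=\sum b_i^*\times b_i$ of the diagonal, where the $b_i$ form a basis of $H_1(Y;\QQ)\oplus H_2(Y;\QQ)$. The linking numbers of $C-\Theta$ with $C$ and with $\Theta$ are fixed combinations of intersection numbers in $Y\times Y$ among the diagonal and the two factors. They are therefore universal.

To find the self-linking number of $\Theta$, write $b_i=\partial c_i$ in $X$. Intersecting $\sum b_i^*\times c_i$ with the push-off of $\Theta$ gives $\pm\operatorname{tr}S_1\pm\operatorname{tr}S_2$. Here $S_j$ is the endomorphism of $H_j(Y;\QQ)$ which sends $\partial c$ to the intersection of $c$ with a positive push-off of $Y$.

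By admissibility, $H_j(Y;\QQ)=K^+\oplus K^-$, where classes in $K^\pm$ bound in $\tX_\pm$. If $b\in K^+$ bounds $c\subset\tX_+$, then the intersection of $c$ with the next lift of $Y$ defines a class $Nb\in K^+$. The intersection with the $l$-th lift is $N^lb$. This vanishes for large $l$, so $N$ is nilpotent. The same holds for $K^-$. Projecting to $X$, we see that $S_j$ is unipotent on $K^+$ and nilpotent on $K^-$, up to a universal sign. So $\operatorname{tr}S_j=\pm k_j$.
\end{proof}

\subsection{The anti-self-dual operator on the periodic end}
The following is a version of \cite[Proposition 5.1]{Taubes} for an arbitrary cross-section.

\begin{lem}
\label{lem:ASDIndex}
We have $\ind_+P_2=\frac12(1+e(Q)+k_1-k_2+\sigma(Q))$. In particular, $\ind_+P_2\equiv0$.
\end{lem}

\begin{proof}
For $j=1,2$, both $H^j(\tX;\RR)$ and $H_c^{j+1}(\tX;\RR)$ vanish. So the end has no cohomology in these degrees, and $H^j_c(X_+)\cong H^j(X_+)$. Thus $b_3(X_+)=b_1(X_+)$ and the intersection form is non-degenerate. Novikov additivity gives $\sigma(X_+)=\sigma(Q)$, and the Mayer-Vietoris sequence gives $e(X_+)=e(Q)+k_1-k_2$. It therefore suffices to show that $\sD$, acting on forms with $e^{\eps\tau}a\in L^2_1$, has index $b_1(X_+)-1-b^+(X_+)$.

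We use the Fourier-Laplace transform, with $\eps$ small. A harmonic function of growth $O(e^{\eps\tau})$ is asymptotic to a constant plus a multiple of a harmonic lift of $\tau$. Its flux is zero, so it is constant. A form in the kernel of $\sD$ is closed by Stokes' theorem. Since every class in $H^1(X_+)$ has a compactly supported representative, the kernel is $H^1(X_+)$.

The cokernel consists of the constants and the closed self-dual forms $\omega$ of growth $O(e^{\eps\tau})$. Such a form decays exponentially, because $(d^+d^{+,*})_z$ is invertible for $|z|=1$. The weighted de Rham complex of $\tX$ is exact and $H^3_c(\tX)=0$, so $\omega$ differs from a compactly supported form by the differential of a decaying form. Hence $[\omega]^2=\|\omega\|^2$ for real $\omega$, and these forms span a positive subspace of $H^2_c(X_+)$. A compactly supported class orthogonal to this subspace has a decaying anti-self-dual representative, so the subspace is maximal.
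\end{proof}

\section{Completion of proof of main theorem}
\label{sec:Completion}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Proposition \ref{prop:Index} and Lemma \ref{lem:ASDIndex} give $a_2\equiv2\mathcal L$. Proposition \ref{prop:Linking} then gives $I-a_2\equiv4\mathcal L$, so $\mathcal L\equiv\pm\lFO(X)$ by Proposition \ref{prop:SU3}. On the other hand, Propositions \ref{prop:Monopole} and \ref{prop:Index} give $\pm\Nsw\equiv\mathcal L\pm w$. Thus there are universal signs $\eps_1,\eps_2$ and a universal affine function $u$ such that
\begin{equation}
\label{eq:Final}
\eps_1\Nsw-w+\eps_2\lFO(X)=u\bigl(\sigma(Q),e(Q),p_1(Q,\theta),k_1,k_2\bigr).
\end{equation}

The left-hand side does not depend on $Y$, $Q$, or $\theta$. Changing $\theta$, and taking the connected sum of $Q$ with $S^2\times S^2$ or a K3 surface, varies the first three arguments in independent directions. Adding a trivial one-handle to $Y$ on one side or the other increases $k_1$ or $k_2$ by one and fixes the other. Hence $u$ is constant.

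By Theorem \ref{thm:MRS}, the difference $\Nsw-w$ is independent of the metric. If $\eps_1=-1$, then \eqref{eq:Final} would make $w$ itself independent of the metric. But for product metrics on $S^1\times S^3$ and small $\vartheta$, the change in $w$ is the spectral flow of the Dirac operator on $S^3$. This is non-zero along the family of Berger metrics \cite{Hitchin}. So $\eps_1=1$, and
$$
\lSW(X)+\eps_2\lFO(X)=u
$$
for every admissible $X$. Equation \eqref{eq:Product} for $Y=S^3$ gives $u=0$. The same equation for the Poincar\'e homology sphere, whose Casson invariant is non-zero, gives $\eps_2=1$.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor:FO} and \ref{cor:Homotopy}]
Theorems \ref{thm:Main} and \ref{thm:MRS} give $\lFO(X)=\pm\Roh(X)$ modulo two. For a $\ZZ[\ZZ]$-homology $S^1\times S^3$ the Rohlin invariant is an integer modulo two \cite{RS2}, so the sign is immaterial. If $\pi_1(X)$ has no irreducible $\SU(2)$ representation, then $\lFO(X)=0$ and so $\Roh(X)=0$. This applies to every homotopy $S^1\times S^3$.

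Finally, identify the two ends of a simply connected homology cobordism from a homology sphere $Y$ to itself. The result is a homology $S^1\times S^3$, say $X$, with $\pi_1(X)=\ZZ$ and $\Roh(X)=\Roh(Y)$. Since $H_1(\tX)=0$, Milnor duality \cite{Milnor} shows that $X$ is admissible. Hence $\Roh(Y)=0$.
\end{proof}

\end{document}
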